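\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Smoothness of the stochastic mean curvature flow]{Classical solutions and regularity for the stochastic mean curvature flow of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mean curvature flow of periodic graphs with homogeneous normal noise has a unique classical solution, which is almost surely $C^\infty$ in space at all positive times. This holds in every dimension, for every noise intensity and for all continuous initial data. In dimension one, $L^1$ data suffice. In particular, the solutions that Gess and R\"ockner characterized by stochastic variational inequalities are smooth and satisfy the equation pointwise. The proof is pathwise and covers general quasilinear equations with gradient noise. An example shows that paths with a better modulus of continuity than Brownian motion can create corners.
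\end{abstract}
\maketitle

\section{Introduction}

Mean curvature flow smooths a continuous periodic graph instantaneously. We ask whether this remains true when white noise is added to the normal velocity. The model is
\begin{equation}\label{eq:smcf}
du=\sqrt{1+|\nabla u|^2}\,\dv\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)dt+\alpha\sqrt{1+|\nabla u|^2}\circ d\beta_t
\end{equation}
on the torus $\T^d$, with $\alpha\in\R$ and a real Brownian motion $\beta$. On its own the noise creates corners. It is not of lower order, since parabolic rescaling leaves \eqref{eq:smcf} invariant in law.

For $d=1$ and $|\alpha|\le\sqrt2$, Es-Sarhir and von Renesse \cite{ESR12} constructed variational solutions for $H^1$ data and limit solutions for $L^2$ data. Gess and R\"ockner \cite{GR17} characterized these limits by a stochastic variational inequality (SVI) and proved an estimate of the type
\[
\partial_x\arctan(\partial_xu)\in L^2([\tau,T]\times\Omega;L^2),\qquad\tau>0.
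\]
This does not control the first term of the It\^o form
\[
du=\frac{\alpha^2}2\partial_x^2u\,dt+\Big(1-\frac{\alpha^2}2\Big)\partial_x\arctan(\partial_xu)\,dt+\alpha\sqrt{1+(\partial_xu)^2}\,d\beta_t,
\]
and they did not expect strong solutions to be accessible. Entropy solutions for the slope, with $x$-dependent noise, were later obtained in \cite{DG20}.

In higher dimensions, following \cite{HRR17}, Dabrock, Hofmanov\'a and R\"oger \cite{DHR21} constructed martingale solutions in $L^2_tH^2_x$ for $\alpha=1$ and Lipschitz data. They left open whether these are unique, and whether they agree with the pathwise viscosity solution of Lions and Souganidis \cite{LS98,Sou19}. The latter exists for all $\alpha$ and all continuous data, but is a priori only continuous. For $d=1$ its eventual Lipschitz regularity is proved in \cite{GGLS24}. For related equations, $C^{1,1}$ bounds which may degenerate at exceptional times were found in \cite{GG19,LS20}. Classical solutions are known locally in time \cite{DLN01,XZ26}. For weak solutions with thermal noise see \cite{WZ26}. To our knowledge, global smoothness for large data has been open even for $d=1$.

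We show in Theorem \ref{thm:main} that, for all $d$, all $\alpha$ and all continuous initial data, \eqref{eq:smcf} has a unique classical solution and
\begin{equation}\label{eq:smooth}
\P\big(u\in C((0,T];C^k(\T^d))\text{ for all }k\big)=1.
\end{equation}
For $d=1$ this holds for $L^1$ data, so the SVI solutions of \cite{GR17} satisfy \eqref{eq:smooth}. We also answer both questions of \cite{DHR21} affirmatively for $C^{1,\gamma}$ data, $\gamma>0$. For $d\ge2$ and merely Lipschitz data we show that the viscosity solution belongs to their class, but we do not prove uniqueness in that class.

These results come from a deterministic estimate, Theorem \ref{thm:path}, for
\begin{equation}\label{eq:intro}
du=a(\nabla u):D^2u\,dt+H(\nabla u)\circ d\xi_t .
\end{equation}
It requires the path $\xi$ to be $\frac12$-H\"older continuous only on average over dyadic scales, which is true of Brownian paths. No modulus of continuity satisfied by Brownian motion could replace this condition: in Appendix \ref{app} a path with modulus $C\sqrt{h\log\log(1/h)}$ creates a corner.

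The main difficulty is a H\"older estimate for $\nabla u$. The derivatives of $u$ solve a linear equation with a transport noise whose coefficient is only known to be bounded, so the De Giorgi--Nash--Moser theory for smooth transport noise \cite{ASV25} does not apply. Instead we follow $\nabla u$ along the backward diffusion of the linearized equation, where it is a bounded martingale. This is the probabilistic form of the nonlinear adjoint method \cite{Eva10}. An integration by parts in time then removes $\dot\xi$ and leads to a Poincar\'e inequality for the variance of this martingale. We conclude by hole filling, an idea due to Widman \cite{Wid71}. The other steps adapt known devices: the change of variables along characteristics \cite{LS98,DLN01}, the two-point gradient estimate of Andrews and Clutterbuck \cite{AC09}, and convex functionals of the gradient as in \cite{DHR21}.

\subsection{Notation}
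Functions on $\T^d=\R^d/\mathbb Z^d$ are identified with periodic functions on $\R^d$. We write $A:B=\tr(A^TB)$, and $\|\cdot\|_p$ for the norm of $L^p(\T^d)$. The horizon $T>0$ is arbitrary. Paths are extended by $\xi_t=\xi_0$ for $t<0$, and $\osc(\xi;I)=\sup_{s,t\in I}|\xi_t-\xi_s|$. We fix a smooth probability density $\chi$ supported in the unit ball. The value of $C$ may differ between occurrences.

\section{Quasilinear parabolic problems with rough gradient forcing}\label{sec:path}

We study \eqref{eq:intro} on $\T^d\times[0,T]$ under the assumption
\begin{enumerate}
\item[(A)] $a:\R^d\to\R^{d\times d}$ and $H:\R^d\to\R$ are smooth, and $a(p)$ is symmetric and positive definite for every $p$.
\end{enumerate}
If $u_0$ and $\xi$ are smooth, there is a unique smooth solution. It obeys the comparison principle, and $\|\nabla u(t)\|_\infty\le\|\nabla u_0\|_\infty$ (see \cite[Ch.~VI]{LSU68}, \cite[Ch.~XII]{Lie96}).

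\begin{defn}\label{def:path}
Let $u_0$ and $\xi$ be continuous. A function $u$ is the \emph{pathwise solution} of \eqref{eq:intro} if, whenever smooth data $(u_0^n,\xi^n)$ converge uniformly to $(u_0,\xi)$, the corresponding solutions converge uniformly to $u$.
\end{defn}

This property characterizes the Lions--Souganidis solution \cite{Sou19}, but our proofs do not use their theory. We measure paths by the seminorm
\[
[\xi]_T:=\sup_{t\le T}\,\sup_{n\ge1}\frac1n\sum_{j=0}^{n-1}2^{j/2}\osc(\xi;[t-2^{-j},t]).
\]
It is finite on $C^{1/2}$. It does not increase when $\xi$ is convolved with a probability density supported in $(0,\infty)$. Keeping only the last summand shows that
\begin{equation}\label{eq:xi}
\osc(\xi;[s,t])\le C_\ve[\xi]_T(t-s)^{(1-\ve)/2},\qquad 0<t-s\le1,\ \ve\in(0,1).
\end{equation}

\begin{thm}\label{thm:path}
Assume (A), let $[\xi]_T\le A$ with $A\in(0,\infty)$, and let $u_0\in C(\T^d)$. Then the pathwise solution $u$ exists. If $u_0$ is Lipschitz with constant $L$, then $|\nabla u|\le L$ and the following hold.
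\begin{enumerate}
\item[(i)] For all $k\ge1$ and $\tau>0$ we have $u\in C((0,T];C^k(\T^d))$ and
\[
\sup_{t\in[\tau,T]}\|D^ku(t)\|_\infty\le C(k,\tau,T,L,A).
\]
\item[(ii)] Uniformly for $\tau\le s<t\le T$, with $\delta=\xi_t-\xi_s$ and the right side evaluated at time $s$,
\begin{align*}
u(t)-u(s)={}&(t-s)\,a(\nabla u):D^2u+\delta H(\nabla u)\\
&+\tfrac12\delta^2\,\nabla H(\nabla u)\cdot D^2u\,\nabla H(\nabla u)+O((t-s)^{6/5}).
\end{align*}
\item[(iii)] If $u_0\in C^{1,\gamma_0}(\T^d)$ for some $\gamma_0\in(0,1)$, then $\int_0^T\|D^2u(t)\|_\infty^2dt<\infty$.
\end{enumerate}
\end{thm}

We first prove a priori estimates. In Lemmas \ref{lem:char}--\ref{lem:high}, $u$ is the solution for smooth data $(u_0,\xi)$, and $|\nabla u|\le L$. Constants may depend on $d,a,H,L$, and from Lemma \ref{lem:holder} on also on $T$ and $A\ge[\xi]_T$. They never depend on $\dot\xi$.

Each $\partial_ku$ solves $\partial_tw=a(\nabla u):D^2w+b\cdot\nabla w$, where
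\[
b=\nabla_pa(\nabla u):D^2u+\nabla H(\nabla u)\dot\xi,\qquad(\nabla_pa:M)_l:=\partial_{p_l}a:M.
\]
Let $\sigma=(2a)^{1/2}$, and let $W$ be an auxiliary Brownian motion in $\R^d$, with expectation $\bE$. Given $(x,t)$, solve for $r\in[0,t]$
\[
dX_r=b(X_r,t-r)\,dr+\sigma(P_r)\,dW_r,\qquad X_0=x,
\]
where $P_r=\nabla u(X_r,t-r)$, and put $M_r=D^2u(X_r,t-r)$. By It\^o's formula,
\[
dP_r=M_r\sigma(P_r)\,dW_r,
\]
so $P$ is a martingale bounded by $L$. For $0\le s\le t$ define
\[
V(x;s,t):=\bE|P_{t-s}-P_0|^2\le L^2 .
\]
Orthogonality of martingale increments and the Markov property give
\begin{equation}\label{eq:add}
V(x;s',t)=V(x;s,t)+\bE\,V(X_{t-s};s',s),\qquad s'\le s\le t.
\end{equation}

\begin{lem}\label{lem:char}
Let $0<\tau\le t$. Put $p=\nabla u(x,t)$, $\delta=\xi_t-\xi_{t-\tau}$, $\kappa=\osc(\xi;[t-\tau,t])$ and $\rho=\sqrt\tau+\kappa$. Let
\[
G=x+\delta\nabla H(p)+\sigma(p)W_\tau,\qquad c=u(x,t)-p\cdot x-\delta H(p).
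\]
Then
\begin{gather}
\bE|X_\tau-x|^4\le C\rho^4,\label{eq:disp}\\
\bE|u(G,t-\tau)-p\cdot G-c|\le C\rho\,V(x;t-\tau,t)^{1/2},\label{eq:affine}\\
|u(x,t)-u(x,t-\tau)|\le C\rho.\label{eq:time}
\end{gather}
\end{lem}

\begin{proof}
Write $V=V(x;t-\tau,t)$ and $\Theta=\int_0^\tau|M_r|^2dr$. Ellipticity gives $\bE\Theta\le CV$. Since $P$ is bounded, the Burkholder--Davis--Gundy inequality gives $\bE\Theta^4\le C$. Also $\bE|P_r-p|^2\le V$ for $r\le\tau$.

For smooth $f$, integration by parts yields
\begin{equation}\label{eq:ibp}
\int_0^\tau f(P_r)\dot\xi_{t-r}\,dr=\delta f(p)+R_f,\qquad R_f=\int_0^\tau(\xi_{t-r}-\xi_{t-\tau})\,df(P_r).
\end{equation}
The integrand in $R_f$ is deterministic and bounded by $\kappa$. The quadratic variation of $f(P)$ and the total variation of its drift are at most $C_f\Theta$. Since $V\le L\sqrt V$, we get
\[
\bE|R_f|\le C_f\kappa\sqrt V,\qquad\bE|R_f|^4\le C_f\kappa^4,
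\]
where $C_f$ depends only on the $C^2$ norm of $f$ on $\{|q|\le L\}$.

Taking $f=\nabla H$ gives
\[
X_\tau-G=R_{\nabla H}+\int_0^\tau\nabla_pa(P_r):M_r\,dr+\int_0^\tau(\sigma(P_r)-\sigma(p))\,dW_r.
\]
The middle term is at most $C\sqrt{\tau\Theta}$. This proves \eqref{eq:disp}, and also
\begin{equation}\label{eq:XG}
\bE|X_\tau-G|\le C\rho\sqrt V.
\end{equation}

Next let $Y_r=u(X_r,t-r)-p\cdot X_r$ and $g(q)=(q-p)\cdot\nabla H(q)-H(q)$. It\^o's formula and the equation for $u$ give
\begin{align*}
dY_r&=(P_r-p)\cdot dX_r-H(P_r)\dot\xi_{t-r}\,dr\\
&=(P_r-p)\cdot\big(\nabla_pa(P_r):M_r\,dr+\sigma(P_r)\,dW_r\big)+g(P_r)\dot\xi_{t-r}\,dr.
\end{align*}
Apply \eqref{eq:ibp} with $f=g$. As $Y_0+\delta g(p)=c$, we obtain $\bE|Y_\tau-c|\le C\rho\sqrt V$. The function $y\mapsto u(y,t-\tau)-p\cdot y$ is $2L$-Lipschitz, so \eqref{eq:XG} gives \eqref{eq:affine}. Finally, \eqref{eq:time} follows from \eqref{eq:affine} and $\bE|G-x|\le C\rho$.
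\end{proof}

The next lemma is the Poincar\'e inequality mentioned in the introduction.

\begin{lem}\label{lem:poinc}
Let $0<\tau\le t$ and $\osc(\xi;[t-\tau,t])\le K\sqrt\tau$. Put $\chi_\tau=\tau^{-d/2}\chi(\cdot/\sqrt\tau)$ and $q=\chi_\tau*\nabla u(\cdot,t-\tau)$. Then
\begin{equation}\label{eq:near}
|\nabla u(x,t)-q(y)|^2\le C_{K,R}\,V(x;t-\tau,t)\quad\text{if }|x-y|\le R\sqrt\tau,
\end{equation}
and for all $x,y$
\begin{equation}\label{eq:far}
|\nabla u(x,t)-q(y)|^2\le C_K\Big(1+\frac{|x-y|}{\sqrt\tau}\Big)^2\sup_zV(z;t-\tau,t).
\end{equation}
\end{lem}

\begin{proof}
With $p,c,G$ as in Lemma \ref{lem:char},
\[
q(y)-p=\int\nabla\chi_\tau(y-z)\big(u(z,t-\tau)-p\cdot z-c\big)\,dz.
\]
The Gaussian vector $G$ has covariance $2\tau a(p)$, and its mean is within $CK\sqrt\tau$ of $x$. So its density is at least $C_{K,R}^{-1}\tau^{-d/2}$ on $B_{\sqrt\tau}(y)$. Since $|\nabla\chi_\tau|\le C\tau^{-(d+1)/2}$, \eqref{eq:near} follows from \eqref{eq:affine}.

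Using \eqref{eq:near} twice with $R=1$ bounds $|q(y)-q(y')|^2$ by $C_K\sup_zV(z;t-\tau,t)$ whenever $|y-y'|\le\sqrt\tau$. Summing such increments along the segment from $x$ to $y$ gives \eqref{eq:far}.
\end{proof}

\begin{lem}\label{lem:holder}
There is $\gamma\in(0,1]$ such that, for each $t_0>0$ and some $C_0=C_0(t_0)$,
\begin{equation}\label{eq:holder}
|\nabla u(x,t)-\nabla u(y,s)|\le C_0\big(|x-y|+|t-s|^{1/2}\big)^\gamma,\qquad s,t\in[t_0,T].
\end{equation}
One may take $t_0=0$ if $\gamma$ and $C_0$ are allowed to depend on $\gamma_0$ and $\|u_0\|_{C^{1,\gamma_0}}$.
\end{lem}

\begin{proof}
Fix $t_1\in(0,T]$ and define
\[
\Phi(s):=\sup\{V(x;s,t):x\in\R^d,\ s\le t\le t_1\},\qquad s\in[0,t_1].
\]
Then $\Phi\le L^2$, and $\Phi$ is non-increasing by \eqref{eq:add}. Call $j\ge0$ \emph{good} if
\[
\osc(\xi;[t_1-2^{-j},t_1])\le2A\,2^{-j/2}.
\]

\textbf{Step 1: Hole filling.} We claim that there is $\theta\in(0,1)$, independent of $t_1$, such that
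\begin{equation}\label{eq:contr}
\Phi(t_1-2^{-j-1})\le\theta\,\Phi(t_1-2^{-j})\quad\text{if $j$ is good and }2^{-j}\le t_1.
\end{equation}
Put $\tau=2^{-j-1}$, $s=t_1-\tau$, $s'=t_1-2\tau$ and $K=3A$. Let $t\in[s,t_1]$, start the diffusion at $(x,t)$, and set $Z=X_{t-s}$. Let $q=\chi_\tau*\nabla u(\cdot,s')$. Since $V(x;s,t)$ is the variance of $\nabla u(Z,s)$,
\[
V(x;s,t)\le\bE|\nabla u(Z,s)-q(x)|^2.
\]
Let $R\ge1$ and apply Lemma \ref{lem:poinc} on $[s',s]$. We use \eqref{eq:near} on the event $|Z-x|\le R\sqrt\tau$ and \eqref{eq:far} on its complement. By \eqref{eq:disp},
\[
V(x;s,t)\le C_{K,R}\,\bE V(Z;s',s)+C_KR^{-2}\Phi(s').
\]
Fix $R$ with $C_KR^{-2}\le\frac12$ and write $C_*=C_{K,R}$. By \eqref{eq:add},
\[
(C_*+1)V(x;s,t)\le C_*V(x;s',t)+\tfrac12\Phi(s')\le(C_*+\tfrac12)\Phi(s').
\]
This proves \eqref{eq:contr} with $\theta=(C_*+\frac12)/(C_*+1)$.

\textbf{Step 2: Iteration.} Let $j_0$ be the least $j\ge0$ with $2^{-j}\le t_1$, and let $n>2j_0$. Since $[\xi]_T\le A$, at least $n/2$ indices in $\{0,\dots,n-1\}$ are good. Let $j$ be the largest of them. Then $j\ge j_0$, and at least $n/2-j_0-1$ good indices lie in $[j_0,j)$. Hence
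\[
\Phi(t_1-2^{-j})\le L^2\theta^{n/2-j_0-1}.
\]
By \eqref{eq:far} with $\tau=2^{-j}$,
\[
|\nabla u(x,t_1)-\nabla u(y,t_1)|^2\le C\theta^{n/2-j_0}\quad\text{if }|x-y|\le2^{-n/2}.
\]
For $n\le2j_0$ this is trivial. Writing $\theta=4^{-\gamma_1}$, so that $\gamma_1\in(0,\frac12]$, we obtain
\begin{equation}\label{eq:space}
|\nabla u(x,t)-\nabla u(y,t)|\le C(|x-y|/t)^{\gamma_1},\qquad t\in(0,T].
\end{equation}

\textbf{Step 3: Time regularity.} We have $\nabla u(x,t)=\bE\nabla u(X_{t-s},s)$. If $\nabla u(s)$ is H\"older continuous with exponent $\gamma'$ and constant $C'$, then \eqref{eq:disp} and \eqref{eq:xi} give
\[
|\nabla u(x,t)-\nabla u(x,s)|\le CC'(t-s)^{\gamma'/4}.
\]
Together with \eqref{eq:space} this proves \eqref{eq:holder} for $t_0>0$.

For $C^{1,\gamma_0}$ data, the choice $s=0$ shows that the left side of \eqref{eq:space} is at most $C(|x-y|^{\gamma_0}+t^{\gamma_0/4})$. Use this bound if $t\le|x-y|^{1/2}$, and \eqref{eq:space} otherwise. The result is a spatial H\"older bound that is uniform on $[0,T]$, and time regularity follows as before.
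\end{proof}

For higher derivatives we remove the forcing by a change of variables.

\begin{lem}\label{lem:transf}
There is $\ve_1>0$ with the following property. Suppose that $|D^2u|\le\mu$ on a time interval $I$, and that $\zeta$ is a smooth function on $I$ with $\mu|\zeta|\le\ve_1$. Writing $p=\nabla u(x,t)$, the relations
\[
y=x+\zeta_t\nabla H(p),\qquad v(y,t)=u(x,t)+\zeta_t\big(p\cdot\nabla H(p)-H(p)\big)
\]
define a smooth periodic function $v$. It satisfies $\nabla v(y,t)=p$, $|D^2v|\le2\mu$, $|v-u|\le C|\zeta_t|$ and
\begin{equation}\label{eq:v}
\partial_tv=F(\zeta_t,\nabla v,D^2v)+H(\nabla v)(\dot\xi-\dot\zeta),
\end{equation}
where $F(z,p,N)=a(p):N(I-zD^2H(p)N)^{-1}$. For $|p|\le L$, $|N|\le2\mu$ and $\mu|z|\le\ve_1$,
\begin{equation}\label{eq:F}
|F-a(p):N|\le C|z|\mu^2,\qquad|\partial_NF-a(p)|\le C|z|\mu,\qquad|\partial_pF|\le C\mu.
\end{equation}
\end{lem}

\begin{proof}
Choose $\ve_1$ with $4\ve_1|D^2H|\le1$ on $\{|p|\le L\}$. Then \eqref{eq:F} follows from the Neumann series. With $M=D^2u$ we have $\partial y/\partial x=I+\zeta D^2H\,M$. Hence $x\mapsto y$ is a diffeomorphism of $\R^d$ which commutes with integer translations.

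Differentiating the definition of $v$ in $x$ gives $\nabla v(y,t)=p$. Therefore $N:=D^2v(y,t)$ equals $M(I+\zeta D^2H\,M)^{-1}$, which is equivalent to $M=N(I-\zeta D^2H\,N)^{-1}$. Differentiating in $t$ at fixed $x$ gives
\[
\partial_tv+p\cdot\partial_ty=\partial_tu-H(p)\dot\zeta+p\cdot\partial_ty,
\]
which is \eqref{eq:v}. The bound on $v-u$ follows from $|y-x|\le C|\zeta_t|$ and $|\nabla v|\le L$.
\end{proof}

\begin{lem}\label{lem:high}
Assume \eqref{eq:holder} for some $t_0\ge0$. Then, with constants depending also on $C_0$ and $\gamma$,
\[
\|D^2u(t)\|_\infty\le C(t-t_0)^{-1/(2+\gamma)},\qquad\sup_{t\in[t_0+\tau,T]}\|D^ku(t)\|_\infty\le C_{k,\tau}.
\]
\end{lem}

\begin{proof}
Let $Q_r=B_r(x_1)\times(t_1-r^2,t_1]$. We use the following linear estimate. Let $\mathsf A_0$ be a constant positive definite matrix, and let $w$ be a smooth solution of
\[
\partial_tw=\mathsf A:D^2w+\mathsf B\cdot\nabla w\ \text{ in }Q_r,\qquad|\mathsf A-\mathsf A_0|\le\ve_0,\quad|\mathsf B|\le1/r.
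\]
Then
\begin{equation}\label{eq:CN}
r^{1/2}[w]_{1/2}+r\sup|\nabla w|+r^{3/2}[\nabla w]_{1/2}\le C\osc_{Q_r}w,
\end{equation}
where the supremum and the parabolic H\"older seminorms are taken over $Q_{r/2}$. Here $\ve_0$ and $C$ depend only on $d$ and the ellipticity of $\mathsf A_0$. This is the interior $W^{2,1}_q$ estimate for small perturbations of constant coefficients, with $q=2(d+2)$, followed by the Sobolev embedding \cite[Ch.~IV, \S\S9--10, and Ch.~II, Lemma 3.3]{LSU68}.

Let $\mu\ge1$ and $r=\mu^{-1-\gamma/2}$. Suppose that $|D^2u|\le\mu$ on $I=[t_1-r^2,t_1]\subset[t_0,T]$. Take $\zeta=\xi-\xi_{t_1}$. By \eqref{eq:xi}, $|\zeta|\le Cr^{1-\gamma/4}$ on $I$, so
\[
\mu|\zeta|\le C\mu^{-\gamma/8},\qquad\mu r=\mu^{-\gamma/2}.
\]
For large $\mu$, Lemma \ref{lem:transf} gives a function $v$ with $v(t_1)=u(t_1)$ and $\partial_tv=F(\zeta,\nabla v,D^2v)$. Since $\nabla v(y,t)=\nabla u(x,t)$ and $|y-x|\le C|\zeta|$, \eqref{eq:holder} yields
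\[
\osc_{Q_r}\nabla v\le Cr^{3\gamma/4}.
\]
Each $w=\partial_kv$ solves $\partial_tw=\partial_NF:D^2w+\partial_pF\cdot\nabla w$. By \eqref{eq:F}, for large $\mu$ the estimate \eqref{eq:CN} applies with $\mathsf A_0=a(\nabla u(x_1,t_1))$. As $x_1$ is arbitrary, there is $\mu_0$ such that
\begin{equation}\label{eq:improve}
\|D^2u(t_1)\|_\infty\le Cr^{3\gamma/4-1}\le C\mu^{1-\gamma/4}\le\mu/4\quad\text{if }\mu\ge\mu_0.
\end{equation}

Now let $t_1$ maximize $(t-t_0)^{1/(2+\gamma)}\|D^2u(t)\|_\infty$ over $[t_0,T]$, with maximum $S$. Suppose that $S\ge1+\mu_0T^{1/(2+\gamma)}$, and put $\mu=2\|D^2u(t_1)\|_\infty$. Then $\mu\ge\mu_0$ and
\[
r^2=(2S)^{-2-\gamma}(t_1-t_0)\le(t_1-t_0)/4.
\]
By maximality, $|D^2u|\le\mu$ on $I$. So \eqref{eq:improve} gives $\mu/2\le\mu/4$, a contradiction. This proves the first bound.

For the second, fix $\mu\ge\mu_0$ such that $|D^2u|\le\mu$ on $[t_0+\tau/2,T]$ and $r^2\le\tau/2$. Let $t_1\ge t_0+\tau$. By \eqref{eq:CN}, $\nabla v$ and $D^2v$ are bounded in $C^{1/2,1/4}(Q_{r/2})$. By \eqref{eq:xi}, $\zeta$ is bounded in $C^{1/4}$. A spatial derivative $w$ of $v$ of order $k\ge1$ solves
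\[
\partial_tw-\partial_NF:D^2w=f,
\]
where $f$ is a smooth function of $\zeta$ and $\nabla v,\dots,D^{k+1}v$. Interior Schauder estimates \cite[Ch.~IV, Theorem 10.1]{LSU68} and induction on $k$ bound all spatial derivatives of $v$ on smaller cylinders. Since $v(t_1)=u(t_1)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}]
\textbf{Step 1: Compactness.} Let $u_0$ be $L$-Lipschitz. Mollify $u_0$ and $\xi$, the latter with kernels supported in $(0,1/n)$, and let $u^n$ be the corresponding solutions. Then $|\nabla u^n|\le L$ and $[\xi^n]_T\le A$. By \eqref{eq:time}, Lemmas \ref{lem:holder} and \ref{lem:high}, and interpolation, a subsequence converges to some $u$. The convergence is uniform on $\T^d\times[0,T]$ and holds in $C([\tau,T];C^k)$ for all $k$ and $\tau>0$. The limit satisfies (i). It also satisfies (iii), by the case $t_0=0$ of those lemmas.

\textbf{Step 2: Identification.} Let $\bar u^n$ be the solutions for any other smooth data $(\bar u_0^n,\bar\xi^n)$ converging uniformly to $(u_0,\xi)$. By comparison we may replace $\bar u^n_0$ by $u_0^n$. Fix $s>0$. By \eqref{eq:time},
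\[
\limsup_n\sup_{t\le s}\|u^n(t)-\bar u^n(t)\|_\infty\le\omega(s):=C\big(\sqrt s+\osc(\xi;[0,s])\big).
\]
On $[s,T]$ we have $|D^2u^n|\le\mu$ with $\mu$ independent of $n$. Apply Lemma \ref{lem:transf} to $u^n$ with $\zeta=\xi^n-\bar\xi^n$, which tends to $0$ uniformly. The resulting $v^n$ satisfies $|v^n-u^n|\le C\|\zeta\|_\infty$. It solves the equation of $\bar u^n$ up to an error of size $C\mu^2\|\zeta\|_\infty$. Comparison gives $\limsup_n\|u^n-\bar u^n\|_\infty\le\omega(s)$ on $[0,T]$. Letting $s\to0$ shows that $u$ is the pathwise solution.

Solutions for smooth data contract the supremum norm. Existence for continuous $u_0$ therefore follows by uniform approximation.

\textbf{Step 3: Proof of (ii).} It suffices to treat $u^n$, with uniform constants, for small $h=t-s$. We omit $n$ and use Lemma \ref{lem:transf} on $[s,t]$ with $\zeta=\xi-\xi_s$. Here $|\zeta|\le Ch^{2/5}$ by \eqref{eq:xi}. The function $v$ inherits $C^k$ bounds from $u$, and $v(s)=u(s)$. By \eqref{eq:v} and \eqref{eq:F},
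\[
\|v(t)-u(s)\|_{C^2}\le Ch,\qquad v(t)=u(s)+h\,(a(\nabla u):D^2u)(s)+O(h^{7/5}).
\]
At time $t$, Taylor's formula with $y=x+\delta\nabla H(p)$ gives
\begin{align*}
v(x)&=v(y)-\delta p\cdot\nabla H(p)+\tfrac12\delta^2\nabla H\cdot D^2v\nabla H+O(|\delta|^3),\\
H(p)&=H(\nabla v(x))+\delta\nabla H\cdot D^2v\nabla H+O(\delta^2).
\end{align*}
Inserting these into the definition of $v$, we find at $(x,t)$
\[
u=v+\delta H(\nabla v)+\tfrac12\delta^2\nabla H(\nabla v)\cdot D^2v\,\nabla H(\nabla v)+O(|\delta|^3).
\]
Together with the bounds on $v(t)-u(s)$, this proves (ii).
\end{proof}

\section{Mean curvature flow of graphs with homogeneous normal noise}

Equation \eqref{eq:smcf} is \eqref{eq:intro} with $\xi=\beta$ and
\[
a(p)=I-\frac{p\otimes p}{1+|p|^2},\qquad H(p)=\alpha\sqrt{1+|p|^2}.
\]
Here $\beta$ is a Brownian motion for a filtration $(\mathcal F_t)$ satisfying the usual conditions. The It\^o form of the equation is
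\begin{equation}\label{eq:ito}
du=\tilde a(\nabla u):D^2u\,dt+H(\nabla u)\,d\beta_t,\qquad\tilde a:=a+\tfrac12\nabla H\otimes\nabla H.
\end{equation}
Note that $u=\alpha\beta_t$ is a solution. Initial data are always $\mathcal F_0$-measurable.

\begin{defn}
A \emph{classical solution} of \eqref{eq:smcf} is an adapted process with paths in $C((0,T];C^2(\T^d))$ which satisfies \eqref{eq:ito} at every $x$, in integrated form on every $[s,t]\subset(0,T]$.
\end{defn}

\begin{thm}\label{thm:main}
Let $d\ge1$ and $\alpha\in\R$.
\begin{enumerate}
\item[(i)] Let $u_0$ take values in $C(\T^d)$. There is a unique classical solution with $\|u(t)-u_0\|_\infty\to0$ a.s.\ as $t\to0$. It is the pathwise solution, it satisfies \eqref{eq:smooth}, and
\begin{equation}\label{eq:grad}
\|\nabla u(t)\|_\infty\le\exp\big((\osc u_0)^2/(2t)\big).
\end{equation}
If $\osc u_0\in L^\infty(\Omega)$, then $\E\int_\tau^T\|D^2u\|_2^2dt<\infty$ for all $\tau>0$. If $\|\nabla u_0\|_\infty\in L^\infty(\Omega)$, this also holds for $\tau=0$.
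\item[(ii)] Let $d=1$ and $u_0\in L^1(\Omega;L^1(\T))$. There is a unique classical solution with $\|u(t)-u_0\|_1\to0$ a.s.\ as $t\to0$, and it satisfies \eqref{eq:smooth}. Any two such solutions obey
\[
\E\|u(t)-\bar u(t)\|_p^p\le\E\|u_0-\bar u_0\|_p^p,\qquad1\le p<\infty.
\]
If $|\alpha|\le\sqrt2$ and $u_0\in L^2(\Omega;L^2(\T))$, then $u$ is the SVI solution of \cite{GR17}.
\item[(iii)] Let $u_0\in C^{1,\gamma_0}(\T^d)$ a.s.\ for some $\gamma_0\in(0,1)$. Every adapted solution of \eqref{eq:ito} on $[0,T]$ which starts from $u_0$, has paths in $L^2(0,T;H^2)$ and has gradient bounded by a deterministic constant, coincides with the solution in (i).
\end{enumerate}
\end{thm}

By \cite[Theorem 3.5]{DHR21}, every martingale solution in the sense of that paper satisfies $|\nabla u|\le L$ if $|\nabla u_0|\le L$. So (iii) applies to these solutions.

The proof requires four lemmas. The first shows that Theorem \ref{thm:path} covers Brownian paths.

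\begin{lem}\label{lem:bm}
Almost surely, $[\beta]_T<\infty$.
\end{lem}

\begin{proof}
Fix $n\ge1$ and $t'\in2^{-n}\mathbb Z\cap[0,T+1]$. Let $I_i=[t'-2^{1-i},t'-2^{-i}]$ for $0\le i<n$, and $I_n=[t'-2^{1-n},t']$. The variables $O_i=2^{i/2}\osc(\beta;I_i)$ are independent, and $\E e^{O_i}\le C$. Hence
\[
\P\Big(\sum_{i=0}^nO_i>\Lambda n\Big)\le C^{n+1}e^{-\Lambda n}.
\]
There are at most $(T+2)2^n$ choices of $t'$. For large $\Lambda$, the Borel--Cantelli lemma shows that a.s.\ $\sum_iO_i\le\Lambda n$ for all such $t'$ and all large $n$.

Given $t\in[0,T]$, choose $t'$ with $t\le t'<t+2^{-n}$. For $j<n$ we have $[t-2^{-j},t]\subset\bigcup_{i\ge j}I_i$, so
\[
\sum_{j<n}2^{j/2}\osc(\beta;[t-2^{-j},t])\le\sum_{j<n}\sum_{i\ge j}2^{(j-i)/2}O_i\le4\sum_iO_i.
\]
The finitely many remaining $n$ are handled by continuity of $\beta$.
\end{proof}

The next lemma uses the method of \cite{AC09}, in which the forcing cancels.

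\begin{lem}\label{lem:grad}
For smooth $u_0$ and a smooth driving path, \eqref{eq:grad} holds.
\end{lem}

\begin{proof}
Let $m=\frac12\osc u_0>0$. By comparison, $\osc u(t)\le2m$. Fix $t_1>0$, put $k=2m/t_1$, and define
\begin{gather*}
\varphi(z,t)=\frac1k\log(1+ke^{km}z)+\frac k2(t_1-t),\\
Z(x,y,t)=u(y,t)-u(x,t)-2\varphi(|y-x|/2,t).
\end{gather*}
Then $Z\le0$ if $t=0$ or $x=y$. Suppose that $Z$ is positive somewhere in $\R^{2d}\times[0,t_1]$. By periodicity it then attains a positive maximum, at a point where $t>0$, $x\ne y$ and $\varphi<m$. The last inequality implies $\varphi'>1$.

At this point $\nabla u(x)=\nabla u(y)=\varphi'e$, where $e=(y-x)/|y-x|$. So the two forcing terms in $\partial_tZ$ cancel. Moving $x$ and $y$ in opposite directions along $e$ gives $\partial_e^2u(y)-\partial_e^2u(x)\le2\varphi''$. Moving them in parallel gives $D^2u(y)\le D^2u(x)$. Since
\[
a(\varphi'e)=(I-e\otimes e)+\frac{e\otimes e}{1+\varphi'^2},\qquad\varphi''=-k\varphi'^2,
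\]
we obtain
\[
0\le\partial_tZ\le-\frac{2k\varphi'^2}{1+\varphi'^2}+k<0,
\]
a contradiction. Thus $Z\le0$ and $\|\nabla u(t_1)\|_\infty\le\varphi'(0,t_1)=e^{km}$.
\end{proof}

\begin{lem}\label{lem:comp}
Let $u,\bar u$ be classical solutions and $w=u-\bar u$. Almost surely, $\max w(t)$ is non-increasing and $\min w(t)$ is non-decreasing on $(0,T]$. If $d=1$ and $\eta\in C^2(\R)$ is convex and non-negative, then for $0<s<t$
\begin{multline}\label{eq:entropy}
\E\Big[\int\eta(w(t))+\int_s^t\!\!\int\eta''(w)(\arctan\partial_xu-\arctan\partial_x\bar u)\,\partial_xw\,\Big|\,\mathcal F_s\Big]\\
\le\int\eta(w(s)).
\end{multline}
\end{lem}

\begin{proof}
Let $u^\vartheta=\bar u+\vartheta w$, and let $\langle\cdot\rangle$ denote the average over $\vartheta\in[0,1]$. Then
\[
dw=(\mathsf A:D^2w+\mathsf B\cdot\nabla w)\,dt+\Sigma\cdot\nabla w\,d\beta,
\]
where
\[
\mathsf A=\langle\tilde a(\nabla u^\vartheta)\rangle,\qquad\mathsf B=\langle\nabla_p\tilde a(\nabla u^\vartheta):D^2u^\vartheta\rangle,\qquad\Sigma=\langle\nabla H(\nabla u^\vartheta)\rangle.
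\]
Jensen's inequality gives $\mathsf A-\frac12\Sigma\otimes\Sigma\ge\bar a:=\langle a(\nabla u^\vartheta)\rangle$. By It\^o's formula and integration by parts,
\[
d\int\eta(w)\le\int\big(-\eta''(w)\nabla w\cdot\bar a\nabla w+\eta'(w)(\mathsf B-\dv\mathsf A)\cdot\nabla w\big)\,dx\,dt+dN,
\]
with a local martingale $N$. If $d=1$, then $\mathsf B=\partial_x\mathsf A$ and $\bar a\,\partial_xw=\arctan\partial_xu-\arctan\partial_x\bar u$. Localization and Fatou's lemma give \eqref{eq:entropy}.

For general $d$, take $\eta(z)=(z-\max w(s))_+^4$. Stop at the first time after $s$ at which the $C^2$ norm of $u$ or $\bar u$ exceeds $n$. Up to that time the drift is at most $C_n\int\eta(w)$, by Young's inequality and $\eta'^2=\frac43\eta\eta''$. Gronwall's lemma gives $\int\eta(w)=0$. Let $n\to\infty$, and interchange $u$ and $\bar u$ to treat the minimum.
\end{proof}

\begin{lem}\label{lem:rel}
Let $u,\bar u$ be adapted solutions of \eqref{eq:ito} on $[s,T]$ with paths in $L^2(s,T;H^2)$ and gradients bounded by a constant $L$. Assume that $\int_s^T\|D^2\bar u\|_\infty^2dt<\infty$ a.s., and put $w=u-\bar u$. There are $\nu\ge1$ and $C$, depending only on $d,\alpha,L$, such that $\mathcal E=\int(e^{\nu|\nabla w|^2/2}-1)\,dx$ satisfies
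\[
d\mathcal E+\|D^2w\|_2^2\,dt\le C\|D^2\bar u\|_\infty^2\,\mathcal E\,dt+dN
\]
for a local martingale $N$.
\end{lem}

\begin{proof}
We have $dw=f\,dt+g\,d\beta$, where
\[
f=\tilde a(\nabla u):D^2w+O(|\nabla w||D^2\bar u|),\qquad\nabla g=D^2w\,\nabla H(\nabla u)+O(|\nabla w||D^2\bar u|).
\]
Let $\Psi(q)=e^{\nu|q|^2/2}$, let it and its derivatives be evaluated at $\nabla w$, and put $\psi=\nabla\Psi=\nu\Psi\nabla w$. The drift of $\mathcal E$ is
\[
\int\big(-f\dv\psi+\tfrac12\nabla g\cdot D^2\Psi\,\nabla g\big).
\]
With $\tilde a=\tilde a(\nabla u)$, two integrations by parts give
\[
\int(\tilde a:D^2w)\dv\psi=\int\tr(D^2\Psi\,D^2w\,\tilde a\,D^2w)-\int\psi_k\big(\partial_k\tilde a^{ij}\partial_{ij}w-\partial_i\tilde a^{ij}\partial_{jk}w\big).
\]
Both formulas follow by mollification in $x$, since the gradients are bounded and the Hessians are square integrable. The last integrand is bounded by
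\[
C_1|D^2w\,\psi||D^2w|+C_1|\psi||D^2w||D^2\bar u|,
\]
with $C_1$ independent of $\nu$.

Now $\tilde a-\frac12\nabla H\otimes\nabla H=a\ge\lambda I$ with $\lambda=(1+L^2)^{-1}$, and $D^2\Psi=\Psi(\nu I+\nu^2\nabla w\otimes\nabla w)$. So the drift is at most the integral of
\begin{multline*}
\Psi\big(-\lambda\nu|D^2w|^2-\lambda\nu^2|D^2w\nabla w|^2+C_1\nu|D^2w\nabla w||D^2w|\big)\\
+C_\nu\big(|D^2w||\nabla w||D^2\bar u|+|\nabla w|^2|D^2\bar u|^2\big).
\end{multline*}
Choose $\nu$ with $\lambda\nu\ge2+C_1^2/(4\lambda)$. The first line is then at most $-2|D^2w|^2$. Young's inequality and $\|\nabla w\|_2^2\le2\mathcal E$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: Continuous data.} By Lemma \ref{lem:bm} and Theorem \ref{thm:path}, the pathwise solution $u$ exists a.s. It is adapted, being the limit of the solutions driven by one-sided mollifications of $\beta$. Lemma \ref{lem:grad} gives \eqref{eq:grad} in the limit.

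The restriction of $u$ to $[s,T]$ is the pathwise solution starting from the Lipschitz function $u(s)$. The seminorm of the shifted path is at most $[\beta]_T$. Theorem \ref{thm:path}(i) therefore yields \eqref{eq:smooth}.

Sum the expansion in Theorem \ref{thm:path}(ii) over partitions of $[s,t]\subset(0,T]$ whose mesh tends to zero. The remainders vanish a.s. The terms containing $\delta$ and $\delta^2$ converge in probability to the It\^o integral and to the correction term in \eqref{eq:ito}. Thus $u$ is a classical solution. It is unique by Lemma \ref{lem:comp}.

If $|\nabla u|\le L$ on $[\tau,T]$ for a deterministic $L$, Lemma \ref{lem:rel} with $\bar u=\alpha\beta$ gives $\E\int_\tau^T\|D^2u\|_2^2dt\le C(d,\alpha,L)$. By \eqref{eq:grad} and $\|\nabla u(t)\|_\infty\le\|\nabla u_0\|_\infty$, this completes the proof of (i).

\textbf{Step 2: $L^1$ data for $d=1$.} Truncate $u_0$ at $\pm n$, mollify at scale $1/n$, and let $u^n$ be the solutions from Step 1. We apply \eqref{eq:entropy} with $C^2$ approximations of $|\cdot|$. Since the initial data are bounded, Lemma \ref{lem:comp} allows us to let $s\to0$. Hence $\|u^n-u^m\|_1$ is a supermartingale on $[0,T]$. By the maximal inequality, $(u^n)$ is Cauchy in probability in $C([0,T];L^1)$.

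We claim that $w^n=u^n-\alpha\beta$ is bounded in probability in $L^\infty(\T)$ at each $t>0$. For $k\ge1$, let $\eta$ vanish on $(-\infty,k-1]$ and satisfy $1_{[k,k+1]}\le\eta''\le1_{[k-1,k+2]}$. Then $\eta(z)\le3(z-k+1)_+$, and \eqref{eq:entropy} gives
\[
\E\int_0^t\!\!\int_{\{k\le w^n\le k+1\}}\partial_xw^n\arctan\partial_xw^n\le3\,\E\int(u_0-k+1)_+.
\]
Suppose that $\min w^n(t)<k$ and $\max w^n(t)>k+1$. By Lemma \ref{lem:comp} the same holds at all earlier times. At each of these times there is an interval, of length $l\le1$, on which $w^n$ stays in $[k,k+1]$ and runs from $k$ to $k+1$. Since $p\arctan p$ is convex, the inner integral is at least $\arctan(1/l)\ge\pi/4$. Using also $\E\|w^n(t)\|_1\le\E\|u_0\|_1$, we get
\[
\P\big(\max w^n(t)>k+1\big)\le\frac{\E\|u_0\|_1}k+\frac{12}{\pi t}\,\E\int(u_0-k+1)_+.
\]
The right side is independent of $n$ and tends to $0$ as $k\to\infty$. The minimum is treated in the same way, which proves the claim.

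Apply \eqref{eq:grad} from time $\tau/4$ and Theorem \ref{thm:path}(i) from time $\tau/2$. It follows that $(u^n)$ is bounded in probability in every $C([\tau,T];C^k)$. By interpolation it converges in probability in all these spaces. The limit $u$ is a classical solution satisfying \eqref{eq:smooth}, and it has paths in $C([0,T];L^1)$.

For the difference $w$ of two classical solutions, \eqref{eq:entropy} and Jensen's inequality give
\[
\E(1\wedge\|w(t)\|_1)\le\E(1\wedge\|w(s)\|_1).
\]
Letting $s\to0$ proves uniqueness. Truncation and mollification are contractions in $L^p$. So the $L^p$ estimate follows from \eqref{eq:entropy} for the approximations and Fatou's lemma.

Finally let $|\alpha|\le\sqrt2$ and $u_0\in L^2(\Omega;L^2)$. It is shown in \cite[Section 3]{GR17} that strong solutions with integrable energy are SVI solutions, and that SVI solutions are contractive in $L^2(\Omega;L^2)$ with respect to their initial data. By (i), each $u^n$ has bounded gradient and lies in $L^2([0,T]\times\Omega;H^2)$, so it is such a strong solution. Hence $u^n(t)$ converges to the SVI solution starting from $u_0$, which therefore equals $u(t)$. This proves (ii).

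\textbf{Step 3: Weak--strong uniqueness.} Let $u$ be a solution as in (iii), and let $\bar u$ be the solution from (i). By Theorem \ref{thm:path}(iii), $\int_0^T\|D^2\bar u\|_\infty^2dt<\infty$ a.s. Thus $\bar u$ solves \eqref{eq:ito} on $[0,T]$, and Lemma \ref{lem:rel} applies with $s=0$. It shows that
\[
\mathcal E(t)\exp\Big(-C\int_0^t\|D^2\bar u\|_\infty^2dr\Big)
\]
is a non-negative local supermartingale starting from $0$. Hence $\nabla u=\nabla\bar u$, and \eqref{eq:ito} gives $u=\bar u$.
\end{proof}

\appendix
\section{Formation of a corner}\label{app}

The next result shows that Theorem \ref{thm:path}, which covers all $C^{1/2}$ paths, fails in every H\"older class of lower exponent. The modulus below is smaller than L\'evy's modulus $\sqrt{2h\log(1/h)}$ of Brownian motion.

\begin{prop}
Let $d=1$ and $\alpha=1$. There are $T>0$, a smooth $u_0$, and a path $\xi\in C([0,T])\cap C^\infty([0,T))$ with
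\[
|\xi_{t+h}-\xi_t|\le C\sqrt{h\log\log(1/h)},
\]
such that the solution of \eqref{eq:smcf} driven by $\xi$ converges uniformly as $t\uparrow T$ to a function satisfying
\[
u(x,T)-u(0,T)\ge|x|/4\quad\text{for }|x|\le1/4.
\]
\end{prop}

\begin{proof}
Let $T\le e^{-6}$, write $\tau=T-t$, and put
\[
K^2=2\log\log\frac1\tau,\qquad\ell=\frac{\sqrt\tau}K,\qquad\dot\xi=\frac{24}\ell,
\]
\[
m=\frac12\exp\Big(\frac4{\log(1/\tau)}-\frac4{\log(1/T)}\Big).
\]
Since $\dot\xi$ is increasing, integration gives the stated modulus. Moreover,
\[
\frac14\le m\le\frac12,\qquad\frac{\dot m}m=-\frac{4e^{-K^2}}\tau,\qquad0\le-\frac{\dot\ell}\ell\le\frac1\tau.
\]

Choose $u_0$ smooth, even and periodic, with $|u_0'|\le1$, with $u_0'=1$ on $[\frac18,\frac38]$, and with $u_0'(x)\ge\frac12\tanh(x/\ell(0))$ on $[0,\frac14]$. The solution is smooth on $[0,T)$, and by \eqref{eq:time} it converges uniformly as $t\uparrow T$. Its slope $v=\partial_xu$ is odd and solves
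\[
\partial_tv=\mathcal Nv:=\frac{\partial_x^2v}{1+v^2}-\frac{2v(\partial_xv)^2}{(1+v^2)^2}+\frac{v\,\partial_xv}{\sqrt{1+v^2}}\,\dot\xi.
\]
By \eqref{eq:disp} with $L=1$, if $T$ is small enough then
\[
v(\tfrac14,t)=\bE u_0'(X_t)\ge1-C\big(\sqrt T+\osc(\xi;[0,T])\big)^4\ge\tfrac12.
\]

For $x\in[0,\frac14]$ let $y=x/\ell$, $\phi=\tanh y$ and $\underline v=m\phi$. Since $\phi''=-2\phi\phi'$,
\[
\mathcal N\underline v\ge\Big(-2-\frac12+\frac6{\sqrt2}\Big)\frac{m\phi\phi'}{\ell^2}\ge\frac{m\phi\phi'K^2}\tau.
\]
Using $y\le(1+y)\phi$, $1+y-K^2\le e^{y-K^2}$ and $\phi'\le4e^{-2y}$, we get
\[
\partial_t\underline v-\mathcal N\underline v\le\frac{m\phi}\tau\Big((1+y-K^2)\phi'-4e^{-K^2}\Big)\le0.
\]
We have $\underline v\le v$ at $t=0$, at $x=0$ and at $x=\frac14$. Comparison gives $v\ge\frac14\tanh(x/\ell)$ on $[0,\frac14]\times[0,T)$. Integrate in $x$ and let $t\uparrow T$, so that $\ell\to0$. Since $u$ is even, the claim follows.
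\end{proof}

\end{document}
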